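\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1.}\ }

\title{Faltings' Isogeny Theorem via Real Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We deduce Faltings' isogeny theorem from textbook facts about abelian varieties. One determinant estimate shows that a Galois-stable group of torsion points has the same closure in the Zariski and Euclidean topologies. The diagonal trick of Xie and Yang, applied to endomorphisms of the underlying real torus, then gives both the Hom theorem and semisimplicity. The proof uses no equidistribution theorem, no reduction modulo $p$, and no case of the Tate conjecture. An appendix obtains finiteness in an isogeny class in the same way.
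\end{abstract}

\maketitle

\section{Introduction}

A complex abelian variety of dimension $g$ has many real subtori which are not algebraic. All of them are thin: if the variety is cut into $n^{2g}$ equal cells, a given proper subtorus is covered by $O(n^{2g-1})$ of the cells. Here is the case $g=1$.

\begin{center}
\begin{tikzpicture}
\foreach \nn/\xx in {3/0,6/3.4,12/6.8}{
  \begin{scope}[shift={(\xx,0)},scale=2.2/\nn]
    \foreach \ii in {1,...,\nn}{\fill[gray!35] (\ii-1,\ii-1) rectangle (\ii,\ii);}
    \draw[gray,very thin,step=1] (0,0) grid (\nn,\nn);
    \draw[thick] (0,0) rectangle (\nn,\nn);
    \draw[thick] (0,0) -- (\nn,\nn);
    \node[below] at (\nn/2,0) {\small $n=\nn$};
  \end{scope}}
\end{tikzpicture}
\end{center}

This note derives the following theorem from that count, the product formula and the maximum principle.

\begin{theorem}[{Faltings \cite[Satz 3, 4]{Fal83}}]\label{thm:main}
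For every abelian variety $A$ over a number field $K$ and every prime $\ell$:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\End_K(A)\otimes\IZ_\ell$ maps isomorphically onto $\End_{\Gal_K}(T_\ell A)$;
\item $V_\ell A$ is a semisimple representation of $\Gal_K$.
\end{enumerate}
\end{theorem}

Following Xie and Yang \cite{XY26}, whose recent proof is our starting point, we call (a) the Hom theorem. Fix embeddings $K\subseteq\bar K\subseteq\IC$. All the arithmetic in our argument goes into one statement.

\begin{theorem}\label{thm:closure}
Let $X$ be an abelian variety over $K$, let $H\subseteq X(\bar K)$ be a $\Gal_K$-stable group of torsion points, and let $C$ be its Zariski closure. Then $H$ is dense in $C(\IC)$ for the Euclidean topology.
\end{theorem}

We call this the closure theorem. The statement is not new, since it follows from the equidistribution theorem of Szpiro, Ullmo and Zhang \cite{SUZ97}. Our two contributions are a short elementary proof of it (\S\ref{sec:closure}) and the observation that it implies Theorem~\ref{thm:main} by linear algebra (\S\ref{sec:main}). These two sections contain the whole proof.

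\heading{Notation and conventions}
A real torus $Y=(\Lambda\otimes\IR)/\Lambda$ has a Tate module $T_\ell Y=\varprojlim Y[\ell^n]=\Lambda\otimes\IZ_\ell$. With $V_\ell Y=\Lambda\otimes\IQ_\ell$ we have $Y[\ell^\infty]=V_\ell Y/T_\ell Y$. A homomorphism of lattices induces compatible maps on the tori and on all these groups, which we denote by one letter. For $Y=A(\IC)$ we recover the usual $T_\ell A$ and $V_\ell A$.

Norms of vectors are always maximum norms. For a number field $K'$, let $w$ run over all embeddings $K'\to\IC$ and all finite primes of $K'$, with $|a|_w=|w(a)|$ and $|a|_w=\mathrm{N}(w)^{-\operatorname{ord}_w(a)}$ respectively. The product formula reads $\sum_w\log|a|_w=0$ for $a\ne0$. A point $x\in\IP^r(K')$ with coordinate vector $P$ has height $h(x)=[K':\IQ]^{-1}\sum_w\log\|P\|_w$.

Apart from basic algebra and analysis, we use three classical facts.
\begin{enumerate}[label=(F\arabic*)]
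\item (Poincar\'e; \cite[\S12]{Mil86}.) An abelian $K$-subvariety of an abelian variety $X$ over $K$ has a complement over $K$, up to isogeny. The algebra $\End_K(X)\otimes\IQ$ is semisimple.
\item (\cite[\S\S A.5, A.7, B.5]{HS00}.) Such an $X$ has an embedding $X\subseteq\IP^s_K$ by a symmetric line bundle $L$. One has $[n]^*L\cong L^{\otimes n^2}$, and $h$ is bounded on the torsion points of $X$. If $X(\IC)=\IC^g/\Lambda$, theta functions lift the embedding to a holomorphic map $\theta:\IC^g\to\IC^{s+1}\smallsetminus\{0\}$.
\item (Hilbert; \cite[\S I.7]{Har77}.) Let $Z\subseteq\IP^r_{\bar K}$ be an irreducible closed subvariety of dimension $g$. The space of forms of degree $d$, modulo those vanishing on $Z$, has dimension asymptotic to $\deg(Z)\,d^g/g!$ as $d\to\infty$.
\end{enumerate}

We also record a formal property of Zariski closures.

\begin{lemma}\label{lem:group}
For $H$ and $C$ as in Theorem~\ref{thm:closure}, $C$ is an algebraic subgroup defined over $K$. The group $H$ meets every geometric component of $C$, and $H\cap C^0$ is Zariski dense in the abelian variety $C^0$. If $H$ is divisible, then $C=C^0$.
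\end{lemma}

\begin{proof}
The closure of a Galois-stable subgroup is a Galois-stable subgroup. Its components are open in it, so $H$ meets each in a dense subset. In particular the finite group $C(\bar K)/C^0(\bar K)$ is a quotient of $H$, and a finite divisible group is trivial.
\end{proof}

\section{Conceptual remarks}

This section compares the argument with earlier ones and says where its ideas come from. The proofs do not depend on it.

\heading{Earlier proofs}
Faltings controls the variation of his height under isogenies and appeals to a finiteness theorem on the moduli space. Masser and W\"ustholz \cite{MW93} bound degrees of isogenies by transcendence methods, starting from the integral relations that an isogeny imposes on periods. The simplest earlier proof we know is \cite{XY26}. It rests on Yuan's non-archimedean equidistribution theorem \cite{Yua08}, on Tate's theorem \cite{Tat66} and semisimplicity over finite fields, and on results about the reduction of abelian subvarieties. Yap \cite[\S2]{Yap26} points out that Looper's Arakelov--Green functions \cite{Loo24} give a more elementary substitute for the first of these inputs. None of them is needed here.

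\heading{Real tori versus special fibers}
We owe to Xie and Yang the idea of producing abelian subvarieties as Zariski closures of torsion groups, and also their \emph{diagonal trick}. The trick factors an $\ell$-adic combination $\sum c_i\gamma_i$ of maps as
\[
x\longmapsto(c_1x,\dots,c_mx),\qquad\text{followed by}\qquad (y_1,\dots,y_m)\longmapsto\sum\gamma_i(y_i).
\]
The first map commutes with Galois, and the second has no $\ell$-adic coefficients. In \cite{XY26} the $\gamma_i$ are homomorphisms of special fibers, and Tate's theorem guarantees that there are enough of them. The complex place is used there only for an illustration \cite[Thm.~3.1]{XY26}, in which the given map is assumed to preserve the period lattices.

We take the $\gamma_i$ to be \emph{continuous} endomorphisms of $A(\IC)$. There are enough of these for a trivial reason: integer matrices span all $\ell$-adic matrices. Thus every subspace of $V_\ell A$ is the kernel of some $\sum c_i\gamma_i$. A single application of the trick then proves both parts of Theorem~\ref{thm:main}, with no reduction to simple varieties and no choice of minimal expressions.

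\heading{Density versus equidistribution}
Equidistribution requires sharp estimates, but crude ones suffice for the closure theorem. The graph of multiplication by $n$ on $X$ has degree at least $n^{2g}$. The part of it lying over a proper real subtorus is covered by $O(n^{2g-1})$ analytic charts of bounded size. The spare factor $n$ absorbs every constant, so the naive height and an arbitrary basis of monomials will do.

The tools in this step are borrowed. The estimate is an interpolation determinant argument in the manner of Bombieri--Pila \cite{BP89} and Laurent \cite{Lau91}; determinants of sections also underlie \cite{Loo24}. The map $x\mapsto(x,nx)$ is the ``stretched embedding'' familiar from lower bounds for heights, as in \cite{DH00}. Finally, the passage from stable subspaces to the Hom theorem is Tate's \cite{Tat66}, in the form used by Faltings.

\section{An elliptic toy example}

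To show the closure theorem at work, we recover a result that Serre \cite[Ch.~IV, \S2.1]{Ser68} deduced from Shafarevich's finiteness theorem. It is not used later.

\begin{proposition}
If $E$ is an elliptic curve over $K$ with $\End_K(E)=\IZ$, then $V_\ell E$ is irreducible.
\end{proposition}

\begin{proof}
Write $E(\IC)=\IC/\Lambda$ and let $\xi_1,\xi_2$ be a basis of $\Hom(\Lambda,\IZ)$. Suppose that $W\subseteq V_\ell E$ is a stable line. It is the kernel of $c_1\xi_1+c_2\xi_2$ for some $c_1,c_2\in\IQ_\ell$. The image of $\{(c_1x,c_2x):x\in W\}$ in $E^2[\ell^\infty]$ is nonzero, divisible and Galois-stable, and it is killed by the continuous character
\[
E(\IC)^2\to\IR/\IZ,\qquad (y_1,y_2)\mapsto\xi_1(y_1)+\xi_2(y_2).
\]
By Theorem~\ref{thm:closure} and Lemma~\ref{lem:group}, this character kills a nonzero abelian $K$-subvariety of $E^2$. It therefore kills the image of a nonzero $K$-homomorphism $x\mapsto(ax,bx)$, where $a,b\in\IZ$. Then $a\xi_1+b\xi_2=0$, which is impossible.
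\end{proof}

\section{The closure theorem}\label{sec:closure}

We first show that on a variety of large degree, many charts are needed to cover a Galois-stable, Zariski dense set of bounded height.

\begin{proposition}\label{prop:det}
Let $Z\subseteq\IP^r_{\bar K}$ be an irreducible closed subvariety of dimension $g\ge1$. Let $S\subseteq Z(\bar K)$ be a Zariski dense, $\Gal_K$-stable set of points of height at most $h_0$. Suppose that $\varphi_1,\dots,\varphi_M:\IC^g\to\IC^{r+1}$ are holomorphic maps such that
\begin{enumerate}[label=\upshape(\roman*)]
\item $1\le\|\varphi_\mu(z)\|\le R$ for all $\mu$ and all $z$ with $\|z\|\le3$;
\item every point of $S$ has a coordinate vector of the form $\varphi_\mu(z)$ with $\|z\|\le1$.
\end{enumerate}
Then $\deg Z\le g!\,\lambda^{g+1}M$ for any integer $\lambda\ge[K:\IQ]h_0+\log R+1$.
\end{proposition}

\begin{proof}
Let $d\ge1$. Choose monomials $F_1,\dots,F_N$ which form a basis of the forms of degree $d$ modulo those vanishing on $Z$. No nontrivial linear combination of them vanishes on $S$. Hence there are $x_1,\dots,x_N\in S$, with coordinate vectors $P_1,\dots,P_N$ over a finite extension $K'$ of $K$, such that
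\[
\Delta:=\det\big(F_i(P_j)\big)_{i,j}\neq0 .
\]
For each embedding or prime $w$ of $K'$, put $\delta_w:=|\Delta|_w\big/\prod_j\|P_j\|_w^d$. The product formula gives
\begin{equation}\label{eq:lower}
\sum_w\log\delta_w=-[K':\IQ]\,d\sum_jh(x_j)\ \ge\ -[K':\IQ]\,dNh_0 .
\end{equation}
Expanding the determinant gives
\begin{equation}\label{eq:trivial}
\delta_w\le1\ \text{ if $w$ is a prime},\qquad \delta_w\le N!\ \text{ if $w$ is an embedding}.
\end{equation}

We improve this bound when $w$ is one of the $[K':K]$ embeddings which are the identity on $K$. As $S$ is Galois-stable, $w(x_j)$ lies in $S$, so it has a coordinate vector $\varphi_{\mu_j}(z_j)$ with $\|z_j\|\le1$. Consider the entire function of one variable
\[
f(t):=\det\big(F_i(\varphi_{\mu_j}(tz_j))\big)_{i,j}.
\]
The ratio defining $\delta_w$ does not change when the vectors $w(P_j)$ are rescaled. So (i) gives
\[
\delta_w\le|f(1)|,\qquad\text{and}\qquad |f(t)|\le N!\,R^{dN}\ \text{ for }|t|\le3 .
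\]

Put $k:=\lambda d$. For $F$ in the $\IC$-span of the $F_i$, require that $F\circ\varphi_1,\dots,F\circ\varphi_M$ all vanish to order at least $k$ at the origin. These are at most $Mk^g$ linear conditions, so the span has a basis in which at least $N-Mk^g$ members satisfy them. Passing to this basis multiplies $f$ by a nonzero constant and makes the corresponding rows divisible by $t^k$. Thus $f$ vanishes at $0$ to some order $\nu\ge k(N-Mk^g)$. The maximum principle for $f(t)/t^\nu$ gives $|f(1)|\le3^{-\nu}N!\,R^{dN}$. Since $\log3>1$, we obtain
\begin{equation}\label{eq:small}
\log\delta_w\le\log N!+dN\log R-k(N-Mk^g).
\end{equation}

In \eqref{eq:lower}, use \eqref{eq:small} for these $[K':K]$ embeddings and \eqref{eq:trivial} for all other $w$. After division by $[K':K]\,dN$, the field $K'$ disappears and we are left with
\[
\lambda-\lambda^{g+1}M\,\frac{d^g}{N}\ \le\ [K:\IQ]\Big(h_0+\frac{\log N!}{dN}\Big)+\log R .
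\]
Let $d\to\infty$. By (F3), $d^g/N\to g!/\deg Z$ and $(\log N!)/(dN)\le(\log N)/d\to0$. Therefore $\lambda-g!\,\lambda^{g+1}M/\deg Z\le\lambda-1$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
By Lemma~\ref{lem:group} we may replace $X$ by $C^0$ and $H$ by $H\cap C^0$. So assume that $H$ is Zariski dense in $X$ and that $g:=\dim X\ge1$. Take $X\subseteq\IP^s_K$, $L$, $\Lambda$ and $\theta$ as in (F2), and let $h_1$ bound the heights of the torsion points. Let $\Omega\subseteq\IC^g$ be a compact set which surjects onto $X(\IC)$. After scaling $\theta$, there is a constant $\rho$ such that
\[
1\le\|\theta\|\le\rho\quad\text{on the compact set }\Omega+\{z:\|z\|\le3\}.
\]

Suppose that the Euclidean closure $Y$ of $H$ is not $X(\IC)$. Being a closed subgroup, $Y$ is then a finite union of translates of a real subtorus of dimension at most $2g-1$. So for each $n\ge1$ there are $M=O(n^{2g-1})$ points $a_1,\dots,a_M\in\Omega$ such that every point of $Y$ is the class of some $a_\mu+z/n$ with $\|z\|\le1$. Choose $b_\mu\in\Omega$ with $b_\mu\equiv na_\mu\pmod\Lambda$.

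Embed $X\times X$ in projective space by the Segre map, and set
\[
Z_n:=\{(x,nx):x\in X\},\qquad S_n:=\{(x,nx):x\in H\},\qquad
\varphi_\mu(z):=\theta(a_\mu+z/n)\otimes\theta(b_\mu+z).
\]
The set $S_n$ is Galois-stable and Zariski dense in $Z_n$. Maximum norms are multiplicative on tensor products, so the points of $S_n$ have height at most $h_0:=2h_1$, and condition (i) of Proposition~\ref{prop:det} holds with $R:=\rho^2$. Condition (ii) holds because $n(a_\mu+z/n)\equiv b_\mu+z\pmod\Lambda$. Neither $h_0$ nor $R$ depends on $n$, so the proposition gives
\[
\deg Z_n=O(n^{2g-1}).
\]
But the isomorphism $X\to Z_n$ pulls $\mathcal O(1)$ back to $L\otimes[n]^*L\cong L^{\otimes(1+n^2)}$. Hence $\deg Z_n=(1+n^2)^g\deg X\ge n^{2g}$, a contradiction for large $n$.
\end{proof}

\section{The Hom theorem and semisimplicity}\label{sec:main}

Let $A$ be an abelian variety over $K$ with period lattice $\Lambda$. Since $\End_K(A)\subseteq\End(\Lambda)$, we have
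\[
D_\ell:=\End_K(A)\otimes\IQ_\ell\ \subseteq\ \End(\Lambda)\otimes\IQ_\ell=\End_{\IQ_\ell}(V_\ell A).
\]
The algebra $D_\ell$ is semisimple by (F1), as semisimplicity is preserved by extension of scalars in characteristic zero. Fix a $\IZ$-basis $\gamma_1,\dots,\gamma_m$ of $\End(\Lambda)$, and define a continuous homomorphism
\begin{equation}\label{eq:G}
G:A(\IC)^m\to A(\IC),\qquad G(y_1,\dots,y_m):=\sum_i\gamma_i(y_i).
\end{equation}

\begin{proposition}\label{prop:idempotent}
Every $\Gal_K$-stable subspace $W\subseteq V_\ell A$ is the kernel of an idempotent of $D_\ell$.
\end{proposition}

\begin{proof}
Choose any $\IQ_\ell$-linear endomorphism of $V_\ell A$ with kernel $W$, and write it as $\sum_ic_i\gamma_i$ with $c_i\in\IQ_\ell$. It equals $G\circ c$, where
\[
c:V_\ell A\to V_\ell(A^m),\qquad c(x):=(c_1x,\dots,c_mx).
\]
The $c_i$ are scalars, so $c$ is Galois-equivariant. The image $H$ of $c(W)$ in $A^m[\ell^\infty]$ is therefore a Galois-stable divisible group, and $G$ kills it. By Lemma~\ref{lem:group} its Zariski closure $C$ is an abelian $K$-subvariety of $A^m$. By Theorem~\ref{thm:closure} and continuity, $G$ kills $C(\IC)$, and hence $V_\ell C$.

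Since $H\subseteq C$, the image of $c(W)$ in $V_\ell(A^m/C)$ lies in the lattice $T_\ell(A^m/C)$. Being a $\IQ_\ell$-subspace, this image is zero, that is, $c(W)\subseteq V_\ell C$. Altogether
\[
W\subseteq c^{-1}(V_\ell C)\subseteq\ker(G\circ c)=W .
\]

By (F1), $V_\ell C$ is the kernel of a projector in $\End_K(A^m)\otimes\IQ$, which we write as a matrix $(u_{ji})$ over $\End_K(A)\otimes\IQ$. So $W=c^{-1}(V_\ell C)$ is the common kernel of the $m$ elements $\sum_ic_iu_{ji}\in D_\ell$. As $D_\ell$ is semisimple, the left ideal they generate is $D_\ell e$ for an idempotent $e$. Then $\ker e=W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Proposition~\ref{prop:idempotent}, the image of the idempotent is a Galois-stable complement to $W$. This proves (b).

The map in (a) is injective because $\End_K(A)\otimes\IZ_\ell\subseteq\End(\Lambda)\otimes\IZ_\ell=\End_{\IZ_\ell}(T_\ell A)$. Let $\psi\in\End_{\Gal_K}(T_\ell A)$. Its graph in $V_\ell(A\times A)$ is Galois-stable. By Proposition~\ref{prop:idempotent} for $A\times A$, the graph is the kernel of a $2\times2$ matrix over $D_\ell$. If $\alpha\in\End_{\IQ_\ell}(V_\ell A)$ commutes with $D_\ell$, then $\alpha\oplus\alpha$ commutes with this matrix and so preserves the graph. This means that $\alpha\psi=\psi\alpha$. The double centralizer theorem for the semisimple algebra $D_\ell$ now gives $\psi\in D_\ell$.

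It remains to remove denominators. A $K$-endomorphism of $A$ which is divisible by $n\ge1$ in $\End(\Lambda)$ kills $A[n]$, so it is divisible by $n$ in $\End_K(A)$. Hence $\End(\Lambda)/\End_K(A)$ is torsion-free, and so is $\End_{\IZ_\ell}(T_\ell A)/(\End_K(A)\otimes\IZ_\ell)$. The class of $\psi$ in the latter group is torsion, so it is zero.
\end{proof}

\appendix
\section{Finiteness in an isogeny class}

Faltings also proved that a $K$-isogeny class contains finitely many $K$-isomorphism classes. Proofs through finite fields are given in \cite[Appendix~A]{XY26} and \cite{Yap26}. Real tori shorten this argument too. We take two ideas from Yap: using the largest Galois-stable torsion group in a kernel, and reducing to a finiteness statement for abelian subvarieties.

For the latter we quote a theorem of Lenstra, Oort and Zarhin \cite{LOZ96}: \emph{an abelian variety over any field $k$ has only finitely many abelian $k$-subvarieties up to $k$-isomorphism.} It is not used in the main text.

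\begin{theorem}
Let $A$ be an abelian variety over a number field $K$. There is one abelian variety $B$ over $K$ in which every abelian variety $K$-isogenous to $A$ embeds over $K$. In particular, these varieties fall into finitely many $K$-isomorphism classes.
\end{theorem}

\begin{proof}
Take $G$ as in \eqref{eq:G}. Let $H$ be the group of torsion points of $A^m$ all of whose $\Gal_K$-conjugates lie in $\ker G$, and let $C$ be its Zariski closure. By Theorem~\ref{thm:closure}, $C(\IC)\subseteq\ker G$. Put $B:=A^m/C$.

Let $A\to A'$ be a $K$-isogeny with kernel $\Phi$. The real tori $A'(\IC)$ and $A(\IC)$ have the same dimension, so they are isomorphic. Hence $\Phi$ is the kernel of a continuous endomorphism $\sum_ic_i\gamma_i$ of $A(\IC)$, where now $c_i\in\IZ$. This endomorphism is $G\circ c$ for the $K$-homomorphism $c=(c_1,\dots,c_m):A\to A^m$. The finite group $c(\Phi)$ is Galois-stable and killed by $G$, so it lies in $H$. On complex points we get
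\[
\Phi\subseteq c^{-1}(C)\subseteq\ker(G\circ c)=\Phi .
\]
As the characteristic is zero, $c$ induces an embedding of $A'\cong A/\Phi$ into $B$. The last assertion follows from \cite{LOZ96}.
\end{proof}

\end{document}
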